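\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On the Tails of the Index Distribution for Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the tails of the number of positive eigenvalues of an $n\times n$ real ($\beta=1$) or complex ($\beta=2$) Wigner matrix with sub-Gaussian entries, discrete entries included. An excess of at least $\kappa$ over $n/2$ has probability $\exp[-(1+o(1))\beta\pi^2\kappa^2/(2\log(n/\kappa))]$ throughout the range $\sqrt{\log n}\ll\kappa\ll n$. The Coulomb gas law for Gaussian matrices is thus universal in this range, and it is not universal beyond it. The corresponding law holds for every bulk interval.
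\end{abstract}

\maketitle

\section{Introduction}

The index of a Hermitian matrix is the number $n_+$ of its positive eigenvalues. It classifies the stationary points of a random landscape, and in that application the rare values matter as much as the typical ones. For Gaussian matrices they can be studied through integrable systems or the Coulomb gas. Neither method survives a change in the law of the entries, so one would like to know how far into the tails the Gaussian answers remain valid.

Write $p(n_+,n)$ for the distribution of the index of an $n\times n$ random matrix, $\Delta_n$ for its variance, and
\begin{equation}\label{MGF}
Z_n(s)=\sum_{n_+=0}^n e^{-sn_+}p(n_+,n).
\end{equation}
For the Gaussian unitary ensemble, Witte and Forrester \cite{WF} identified (\ref{MGF}) as a $\tau$-function of the fourth Painlev\'e equation and evaluated $\Delta_n\sim\log n/(2\pi^2)$ exactly. They were following Majumdar et al \cite{MNSV}, whose Coulomb gas calculation for the Gaussian ensembles gave
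\[
p\big((\tfrac12+\delta)n,n\big)\approx e^{-\beta n^2\Phi(\frac12+\delta)},\qquad
\Phi(\tfrac12+\delta)\sim\frac{\pi^2\delta^2}{2\log(1/|\delta|)}\quad(\delta\to0).
\]
The logarithm joins the deviations of order $n$ to the logarithmic variance found in \cite{CGG}, and suggests the single law
\begin{equation}\label{law}
\Prob\big(n_+-\tfrac12n\geq\kappa\big)=\exp\Big(-(1+o(1))\frac{\beta\pi^2\kappa^2}{2\log(n/\kappa)}\Big),\qquad \sqrt{\log n}\ll\kappa\ll n .
\end{equation}
Its analogue for intervals goes back to \cite{FS}; see \cite{HV} for large deviations of the ${\rm Sine}_\beta$ process.

Here we prove (\ref{law}) for all Wigner matrices with sub-Gaussian entries, for example symmetric matrices of independent random signs. No moment matching, density or Gaussian component is assumed. The Theorem of Section \ref{asymptotics} is non-asymptotic, applies to both tails, and covers bulk intervals of every length. The range cannot be enlarged. Its lower end is the scale of the central limit theorem, and for $\kappa=\delta n$ the exponent depends on the law of the entries.

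Earlier sharp results for Wigner matrices concern $\kappa=O(\log n)$. The central limit theorem of \cite{Gu} was extended to them in \cite{BM,LS}. Moderate deviations with $\kappa\ll\log n$ were treated under four matching moments in \cite{DE}, and the scale $\log n$ of optimal rigidity in \cite{BLZ}. The recent works \cite{CL,EK} refine the description of typical fluctuations. For larger $\kappa$ there are upper bounds of stretched exponential type \cite{ESY,TV}, overcrowding estimates \cite{Ng}, and concentration at speed $n^2$ on the macroscopic scale \cite{GZ}. Gaussian tails on all scales are known for $\beta$-ensembles \cite{BMP}, where the loop equations are available. We are not aware of an earlier result that gives even the order of the exponent in (\ref{law}) for general Wigner matrices when $\kappa=n^a$, $0<a<1$.

The obstacle is that the events in question are far rarer than the exceptional events of the usual local semicircle laws. We therefore first prove a local law on the scale $\eta$ which fails with probability only $e^{-c(n\eta)^2}$. The idea is to condition on its failure and to use the chain rule for relative entropy to find a row that is little affected by the conditioning. We then write the index as a martingale, adding one row at a time while the spectral parameter moves along a characteristic. Several ingredients are standard: the Schur complement equation and its use across scales \cite{ESY,CMS}, martingales indexed by rows \cite{BY}, and characteristics, which are familiar from Dyson Brownian motion \cite{HL,SW}.

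\section{Wigner matrices and their minors}

\subsection{Resolvent identities}
Let $X=n^{-1/2}(x_{ik})$ be real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$). The entries $x_{ik}$, $i\le k$, are independent and centred, with $\E\exp(|x_{ik}|^2/K_0^2)\le2$. Off the diagonal $\E|x_{ik}|^2=1$, and for $\beta=2$ the real and imaginary parts are independent with equal variances. The entries need not be identically distributed.

Fix $\sigma\in(0,1)$, and call $E=-2\cos\theta$, $0<\theta<\pi$, a \emph{bulk energy} if $\sin\theta\ge\sigma$. The positive constants $C,c$ may change from line to line. They, and the constants in $O(\cdot)$, depend only on $K_0$ and $\sigma$.

Let $X_j$ be the leading $j\times j$ minor. For any principal minor $W$ of $X$ and $\eta=\im z\in(0,2]$ put
\[
G=(W-z)^{-1},\qquad S=\frac1n\tr G,\qquad d=\frac\eta n\sum_i|G_{ii}|^2 ,
\]
where the normalisation is always by $n$. Then $\|G\|\le1/\eta$ and $\|G\|_\HS^2=n\im S/\eta$. If $f$ is $S$ or $G_{ii}$ then $|f'|\le\im f/\eta$, and so for $\rho\ge\eta$
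\begin{equation}\label{mono}
|f(E+i\eta)|\le\frac\rho\eta|f(E+i\rho)|,\qquad \im f(E+i\eta)\ge\frac\eta\rho\im f(E+i\rho).
\end{equation}
Deleting $r$ rows and the corresponding columns changes $G$, extended by zeros, by a matrix of rank at most $r$ and norm at most $2/\eta$. For the smaller minor $\tilde W$ we thus have
\begin{equation}\label{rank}
|S-\tilde S|\le\frac{2r}{n\eta},\qquad d\le2\tilde d+\frac{8r}{n\eta}.
\end{equation}
Let the superscript $(i)$ refer to deletion of the index $i$, and let $n^{-1/2}y$ be the off-diagonal part of the $i$-th column of $W$. The Schur complement formula reads
\begin{equation}\label{schur}
G_{ii}=-\frac1{z+S^{(i)}+\xi_i},\qquad \xi_i=\frac1n y^*G^{(i)}y-S^{(i)}-X_{ii}.
\end{equation}

For $0<\tau\le1$ let $m_\tau(z)$ be the root of $m^2+zm+\tau=0$ in the upper half plane. It is the Stieltjes transform of a semicircle of mass $\tau$, and $|m_\tau|<\sqrt\tau$. Put $\omega_\tau=z+m_\tau=-\tau/m_\tau$ and
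\[
\mathcal D_\tau=\{z:\ |\re z|\le2,\ 0<\im z\le2,\ \im\omega_\tau(z)\ge\sigma\}.
\]
Since $\omega_\tau'=(1-\tau/\omega_\tau^2)^{-1}$ has positive real part, $\im\omega_\tau$ increases as $z$ moves vertically upwards. On $\mathcal D_\tau$ we have $|m_\tau'|=\tau/|\omega_\tau^2-\tau|\le\sigma^{-2}$.

\subsection{Quadratic forms}
We write $H(\Q|\Prob)$ for relative entropy, and will use repeatedly the inequality
\begin{equation}\label{entropy}
\E_\Q f\le H(\Q|\Prob)+\log\E e^f .
\end{equation}
Let $y$ be a vector of distinct off-diagonal entries $x_{ik}$ from one column. For $A$ Hermitian, and real if $\beta=1$, put $q_A=y^*Ay-\tr A$ and $\psi(A)=\log\E e^{q_A}$. The Hanson--Wright inequality, in the form proved in \cite{RV}, states that
\begin{equation}\label{HW}
0\le\psi(A)\le C\|A\|_\HS^2\quad\text{whenever}\quad\|A\|\le c .
\end{equation}
Applying (\ref{entropy}) to multiples of $q_A$ gives, for every $A$,
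\begin{equation}\label{HWQ}
|\E_\Q q_A|\le C\big(\|A\|_\HS\sqrt h+\|A\|h\big),\qquad h=H(\Q|\Prob).
\end{equation}
Now condition on $W^{(i)}$ in (\ref{schur}), and suppose that $|S^{(i)}|\le4$. Then $\xi_i$ is centred. The same arguments, applied to its real and imaginary parts, give
\begin{equation}\label{xi}
\Prob(|\xi_i|>u)\le Ce^{-cn\eta\min(u,u^2)},\qquad
|\E_\Q\xi_i|\le C\Big(\sqrt{\frac h{n\eta}}+\frac h{n\eta}\Big),
\end{equation}
where $\Q$ is any law for the $i$-th column, with relative entropy $h$.

We also need (\ref{HW}) with its sharp constant. Denote by $A^{\rm d}$ the diagonal part of $A$.

\begin{proposition}\label{sharp}
If $\|A\|\le c$ then
\[
\psi(A)=\frac1\beta\|A\|_\HS^2+O\big(\|A\|^{1/2}\|A\|_\HS^2+\|A^{\rm d}\|_\HS\|A\|_\HS\big).
\]
\end{proposition}
\begin{proof}
For $\beta=2$, splitting $y$ into real and imaginary parts gives a real quadratic form in variables of unit variance, whose squared Hilbert--Schmidt norm is $\frac12\|A\|_\HS^2$. So we may take $\beta=1$.

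Put $a=\|A\|$ and $v=\|A\|^2_\HS$. Let $\E_A$ be the expectation under the law with density $e^{q_A-\psi(A)}$. By convexity this law has relative entropy at most $\E_Aq_A\le\psi(2A)\le Cv$. The same holds for $sB$ in place of $A$, where $B=A-A^{\rm d}$ and $0\le s\le1$. Jensen's inequality places $\psi(A)-\psi(B)$ between $\E_Bq_{A^{\rm d}}$ and $\E_Aq_{A^{\rm d}}$, and both are $O(\|A^{\rm d}\|_\HS\sqrt v+av)$ by (\ref{HWQ}). As $\tr B^2=v-\|A^{\rm d}\|_\HS^2$, it suffices to show that $\psi(B)=\tr B^2+O(\sqrt a\,v)$.

Let $u=By$, so that $u_k$ does not involve $y_k$. Under $\E_{sB}$, and given the other coordinates, $y_k$ has mean $\Lambda_k'(2su_k)$, where $\Lambda_k(t)=\log\E e^{ty_k}$. Taylor's theorem for $|t|\le1$, and convexity with $0\le\Lambda_k\le Ct^2$ otherwise, give $\Lambda_k'(t)=t+O(\min(t^2,|t|))$. Hence
\begin{equation}\label{ode}
\frac d{ds}\psi(sB)=\E_{sB}\sum_ky_ku_k=2s\,\E_{sB}|u|^2+O\Big(\E_{sB}\sum_k\min(|u_k|^3,u_k^2)\Big).
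\end{equation}
By (\ref{HWQ}) applied to $B^2$, we have $\E_{sB}|u|^2=\tr B^2+O(av)$. The last sum in (\ref{ode}) is at most $2\sqrt a\,|u|^2+4F(y)^2$, where
\[
F(y)^2=\sum_k(|u_k|-\sqrt a)_+^2 .
\]
The function $F$ is the distance from $By$ to a cube, so it is convex and $2a$-Lipschitz.

Let $g$ be a standard Gaussian vector. For a large constant $K_1$, comparison of tails gives $\E(\pm y_k-t)_+\le\E(K_1g_k-t)_+$ for $t\ge0$. Both variables are centred, so $y_k$ is dominated by $K_1g_k$ in the convex order. By independence the same is true of $y$ and $K_1g$. Talagrand's inequality $W_2^2\le2H$ for the Gaussian measure \cite{Ta} implies $\log\E e^{\lambda f(g)^2}\le2\lambda\E f(g)^2$ whenever $0\le 4\lambda\|f\|_{\rm Lip}^2\le1$. Therefore
\[
\log\E e^{ca^{-2}F(y)^2}\le Ca^{-2}\,\E F(K_1g)^2\le Ca^{-5/2}\sum_k\E|(Bg)_k|^3\le Ca^{-3/2}v .
\]
By (\ref{entropy}), $\E_{sB}F^2\le C\sqrt a\,v$. Integrating (\ref{ode}) over $[0,1]$ completes the proof.
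\end{proof}

\section{A local law from relative entropy}

The next result controls the trace and the diagonal of the resolvent outside an event of very small probability.

\begin{proposition}\label{local}
Let $1\le j\le n$, $\tau=j/n$, $z\in\mathcal D_\tau$, $\eta=\im z$ and $\ell=n\eta$. For $0<\delta\le1$ the minor $X_j$ satisfies
\[
\Prob\big(|S-m_\tau|\ge\delta\big)+\Prob\big(d\ge\delta+C_0\eta\big)\le Ce^{-c\delta^3\ell^2},
\]
where $C_0$ depends only on $K_0$ and $\sigma$.
\end{proposition}
\begin{proof}
We may assume that $\delta^3\ell^2$, and hence $\delta\ell$, exceeds a large constant. Put $\zeta_p=\re z+i2^p\eta$ for those $p\ge0$ with $2^p\eta\le2$. Let $\cR(z)$ be the event that $X_j$ satisfies
\begin{equation}\label{regular}
|S(\zeta_p)|\le3,\qquad \im\big(\zeta_p+S(\zeta_p)\big)\ge\sigma/4
\end{equation}
for all such $p$. We first prove the bound for the two events intersected with $\cR(z)$. Let $r=\lceil c_1\delta\ell\rceil$, with $c_1$ a small constant. If $j\le r$ then $|S|$, $|m_\tau|$ and $d$ are at most $j/\ell<\delta/2$, and there is nothing to prove. So let $j>r$.

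\emph{Choice of a row.} Let $\mathcal E\subset\cR(z)$ be an event of positive probability determined by $X_j$. Put $\Q=\Prob(\,\cdot\,|\mathcal E)$ and $H=H(\Q|\Prob)=-\log\Prob(\mathcal E)$. Take an independent uniform ordering $\pi$ of $1,\dots,j$, and reveal the minors on $\{\pi(1),\dots,\pi(k)\}$ in succession. By the chain rule $H=h_1+\dots+h_j$. Here $h_k\ge0$ is the mean, under $\Q$, of the relative entropy of the entries revealed at step $k$, given $\pi$ and the previous minor. Hence there is a $k$ with
\[
j-r<k\le j,\qquad h:=h_k\le H/r .
\]
Let $W$ be the minor revealed at step $k$. By (\ref{rank}), if $c_1$ is small then $\Q$-almost surely $W$ and all its minors $W^{(i)}$ satisfy (\ref{regular}) with $4$ and $\sigma/5$ in place of $3$ and $\sigma/4$.

For each index $i$ of $W$ define, with $\max\emptyset=0$,
\[
b_i=\ell\min\big(|\xi_i(z)|,|\xi_i(z)|^2\big)+\max\big\{2^p\ell:\ |\xi_i(\zeta_p)|>\sigma/20\big\}.
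\]
Given a minor $W^{(i)}$ as above, (\ref{xi}) and a sum over $p$ show that $\Prob(b_i>u)\le Ce^{-cu}$, and so $\E e^{cb_i}\le C$. Apply (\ref{entropy}) and (\ref{xi}) conditionally to $i=\pi(k)$, and then average. Given $X_j$ and the index set of $W$, the index $\pi(k)$ is uniform on that set. Writing a bar for the mean over the indices of $W$, we obtain
\begin{equation}\label{averages}
\E_\Q\bar b\le C(1+h),\qquad |\E_\Q\bar\xi(z)|\le C\big(\sqrt{h/\ell}+h/\ell\big).
\end{equation}

\emph{Deterministic estimates for $W$.} We claim that
\begin{equation}\label{Gii}
|G_{ii}(z)|\le C(1+b_i/\ell).
\end{equation}
Call $p$ bad if $|\xi_i(\zeta_p)|>\sigma/20$. At a $p$ which is not bad, (\ref{schur}) gives $|G_{ii}(\zeta_p)|\le C$. This proves (\ref{Gii}) if no $p$ is bad. If the top value of $p$ is bad then $b_i\ge n$, and we use $|G_{ii}|\le1/\eta$. Otherwise let $p$ be the largest bad value. Then $b_i\ge2^p\ell$, while (\ref{mono}) gives $|G_{ii}(z)|\le2^{p+1}|G_{ii}(\zeta_{p+1})|\le C2^p$.

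Put $w=z+S$, so that $\sigma/5\le|w|\le C$. At the point $z$ we have
\begin{equation}\label{expand}
G_{ii}=-\frac1w+\frac{\xi_i}{w^2}+O\Big(\frac{1+b_i}\ell\Big).
\end{equation}
For $|\xi_i|\le\sigma/20$ this is the Taylor expansion of (\ref{schur}), as $|S-S^{(i)}|\le2/\ell$. For $|\xi_i|>\sigma/20$ we have $b_i\ge c\ell(1+|\xi_i|)$, so by (\ref{Gii}) each term is $O(b_i/\ell)$.

\emph{The trace.} Sum (\ref{expand}) over $i$, multiply by $w^2/n$, and return from $W$ to $X_j$ by (\ref{rank}). With $S$ now referring to $X_j$, this gives
\begin{equation}\label{U}
U:=(z+S)(S^2+zS+\tau)=\frac kn\bar\xi+O\Big(\frac{r+\bar b}\ell\Big).
\end{equation}
On $\cR(z)$ we have $|U|=|z+S|\,|S+\omega_\tau|\,|S-m_\tau|\ge\frac14\sigma^2|S-m_\tau|$. Thus $\cR(z)\cap\{|S-m_\tau|\ge\delta\}$ is covered by the four events
\[
\mathcal E=\cR(z)\cap\{\re(\alpha U)\ge\sigma^2\delta/8\},\qquad \alpha\in\{\pm1,\pm i\}.
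\]
For each of them, (\ref{averages}) and (\ref{U}) yield
\[
\sigma^2\delta/8\le C\big(c_1\delta+1/\ell+\sqrt{h/\ell}+h/\ell\big).
\]
As $c_1$ is small and $\delta\ell$ is large, this forces $h\ge c\delta^2\ell$. Hence $H\ge rh\ge c\delta^3\ell^2$.

\emph{The diagonal.} By (\ref{Gii}) and $|G_{ii}|\le1/\eta$, the minor $W$ satisfies $|G_{ii}|^2\le C+Cb_i/(\ell\eta)$. By (\ref{rank}), $X_j$ therefore satisfies $d\le C_0\eta+C(r+\bar b)/\ell$. For $\mathcal E=\cR(z)\cap\{d\ge\delta+C_0\eta\}$, (\ref{averages}) forces $h\ge c\delta\ell$, and so $H\ge c\delta^2\ell^2$.

\emph{Removal of $\cR(z)$.} Suppose that $\cR(z)$ fails, and let $p$ be the largest value at which (\ref{regular}) fails. This is not the top value, since (\ref{regular}) is automatic when $\im\zeta_p>1$. Then $\zeta_{p+1}\in\mathcal D_\tau$ and $\cR(\zeta_{p+1})$ holds. Moreover $|S-m_\tau|>\sigma/2$ at $\zeta_{p+1}$, for otherwise (\ref{mono}) would give (\ref{regular}) at $\zeta_p$. By the bound already proved, $\cR(z)$ fails with probability at most $\sum_pCe^{-c4^p\ell^2}\le Ce^{-c\ell^2}$.
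\end{proof}

\section{A martingale representation}

We consider two kinds of set $I$ with bulk endpoints. For a half-line $I=(E_1,\infty)$ we put $\nu=1$ and, by convention, $|I|=1$. For an interval $I=(E_1,E_2]$ we put $\nu=2$ and $|I|=E_2-E_1$. With $\mu_{\rm sc}$ the semicircle law on $[-2,2]$, let
\[
\cN(I)=\#\{\text{eigenvalues of $X$ in $I$}\}-n\mu_{\rm sc}(I).
\]
In particular $\cN((0,\infty))=n_+-\frac12n$.

Throughout this section $\ell_0$ is an integer with $C\le\ell_0\le\min(n/2,n|I|)$. We put $J=n-\ell_0$, and for $0\le j\le J$
\[
\tau_j=\frac jn,\qquad l_j=n-j,\qquad \delta_j=\frac\sigma4\Big(\frac{\ell_0}{l_j}\Big)^{3/5},\qquad \varepsilon_j=\delta_j^{1/2}+\Big(\frac{l_j}n\Big)^{1/2}.
\]
These satisfy
\begin{equation}\label{sums}
\sum_{j\le J}\delta_j^2\le C\ell_0,\qquad \sum_{j\le J}\varepsilon_j/l_j\le C .
\end{equation}
To an endpoint $E=-2\cos\theta$ we attach $m=e^{i\theta}$ and the characteristic
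\[
z_j=-m^{-1}-\tau_jm=E+\frac{l_j}n\,m,\qquad \eta_j=\im z_j=\frac{l_j}n\sin\theta .
\]
Along it $m_{\tau_j}(z_j)=\tau_jm$ and $\omega_{\tau_j}(z_j)=-1/m$, so $z_j\in\mathcal D_{\tau_j}$ for $j\geq1$. Let $G_j,S_j,d_j$ refer to $X_j$ at the point $z_j$, and put $D_j=S_j-\tau_jm$.

Let $\cG_j$ be the event, determined by $X_j$, that for each endpoint of $I$ the following hold: $d_j\le\delta_j+C_0\eta_j$, and $|S-m_{\tau_j}|\le\delta_j$ at both $z_j$ and $z_j+i\delta_j^{1/2}\eta_j$. The event $\cG_0$ is certain.

\begin{lemma}\label{good}
All of $\cG_0,\dots,\cG_J$ hold outside an event of probability $Ce^{-c\ell_0^2}$. On $\cG_j$,
\begin{equation}\label{derivs}
|S_j|\le2,\qquad d_j\le C\varepsilon_j^2,\qquad |S_j'|\le C\varepsilon_j/\eta_j,\qquad \sup_{|\zeta-z_j|\le\eta_j/2}|S''(\zeta)|\le C/\eta_j^2 .
\end{equation}
\end{lemma}
\begin{proof}
By Proposition \ref{local}, $\cG_j$ fails with probability at most $C\exp(-c\ell_0^{9/5}l_j^{1/5})$, and we sum over $j$. The first two bounds in (\ref{derivs}) are immediate. The last holds because $|\lambda-\zeta|\ge\frac12|\lambda-z_j|$ for real $\lambda$, so that $|S''(\zeta)|\le16\im S_j/\eta_j^2$. Comparing $S_j'$ with the difference quotient between the two points in the definition of $\cG_j$ gives $|S'_j|\le\sigma^{-2}+C\delta_j^{1/2}/\eta_j$.
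\end{proof}

In the rest of this section $\xi_{j+1}$ denotes the quantity in (\ref{schur}) for the last index of $X_{j+1}$, at the point $z_j$. Given $X_j$ it is centred, and on $\cG_j$ it obeys (\ref{xi}) with $n\eta$ of order $l_j$.

\begin{proposition}\label{decomp}
Let $E$ be an endpoint of $I$, and let $N(E)$ be the number of eigenvalues of $X$ in $(-\infty,E]$. Outside an event of probability $Ce^{-c\ell_0^2}$,
\[
\pi\big(N(E)-n\mu_{\rm sc}((-\infty,E])\big)=\sum_{j=0}^{J-1}\im(m\xi_{j+1})+O(\ell_0).
\]
\end{proposition}
\begin{proof}
Put $Y_j=\im\tr\log(X_j-z_j)$, with the principal branch, and $Y_0=0$. We pass from $Y_j$ to $Y_{j+1}$ by first adding a row and then moving the spectral parameter.

By the Schur complement formula, adding the row changes $\tr\log$ by
\[
\log(-z_j-S_j-\xi_{j+1})=\log(m^{-1}-D_j-\xi_{j+1}).
\]
The argument lies in the lower half plane. The branch is the principal one, by continuation in $z$ from $i\infty$. Define $R_{j+1}$ by
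\[
\im\log(m^{-1}-D_j-\xi_{j+1})=-\theta-\im\big(m(D_j+\xi_{j+1})\big)+R_{j+1}.
\]
Next, $z_{j+1}-z_j=-m/n$, and the $z$-derivative of $\tr\log$ is $-nS$. On $\cG_{j+1}$, (\ref{derivs}) shows that moving the parameter changes $\tr\log$ by
\[
mS_{j+1}+O(\varepsilon_{j+1}/l_{j+1})=\tau_{j+1}m^2+mD_{j+1}+O(\varepsilon_{j+1}/l_{j+1}).
\]
On summing, the terms linear in $D_j$ telescope. Since $\pi\mu_{\rm sc}((-\infty,E])=\theta-\frac12\sin2\theta$, we find on $\bigcap_j\cG_j$ that
\begin{equation}\label{YJ}
Y_J=-\pi n\mu_{\rm sc}((-\infty,E])-\sum_{j<J}\im(m\xi_{j+1})+\sum_{j<J}R_{j+1}+O(\ell_0).
\end{equation}

To estimate the remainders, work on $\cG_j$ and drop the indices from $R,\xi,D,G$. For $|\xi|\le\sigma/4$ we expand the logarithm, and otherwise we use that its imaginary part is bounded. This gives
\[
|R|\le C\delta_j^2+C\min(|\xi|,|\xi|^2),\qquad
R=-\tfrac12\im\big(m^2(D+\xi)^2\big)+O(\delta_j^3+|\xi|^3).
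\]
Write $\E_j$ for expectation given $X_j$. Then $\E_j|\xi|^3\le Cl_j^{-3/2}$ by (\ref{xi}). Expanding the square and using (\ref{derivs}),
\[
\E_j\xi^2=\frac2{\beta n^2}\tr G^2+O\Big(\frac1{n^2}\sum_i|G_{ii}|^2+\frac1n\Big)=O(\varepsilon_j/l_j).
\]
Hence $|\E_jR|\le C(\delta_j^2+\varepsilon_j/l_j+l_j^{-3/2})$, and the sum of these bounds is $O(\ell_0)$ by (\ref{sums}).

By truncation write $R=R'+R''$ with $|R'|\le C\delta_j^2$ and $|R''|\le C\min(|\xi|,|\xi|^2)$. Both $\sum|R'|$ and $\sum|\E_jR''|$ are then $O(\ell_0)$. By (\ref{xi}) we have $\E_je^{cl_j|R''|}\le C$, so that
\[
\log\E_je^{t(R''-\E_jR'')}\le Ct^2/l_j^2,\qquad |t|\le c\ell_0 .
\]
Apply the exponential Markov inequality, with $t=\pm c\ell_0$, to the martingale $\sum_j\mathbf 1_{\cG_j}(R''_{j+1}-\E_jR''_{j+1})$. It shows that this martingale is $O(\ell_0)$ outside an event of probability $2e^{-\ell_0^2}$. The sum of the remainders in (\ref{YJ}) is therefore $O(\ell_0)$ outside an event of the required probability.

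Finally let $z=z_J$. For real $\lambda$,
\[
\Big|\pi\mathbf 1_{\lambda\le E}+\im\log(\lambda-z)+\im\frac{z-E}{\lambda-z}\Big|\le C\frac{|z-E|^2}{|\lambda-z|^2}.
\]
For $|\lambda-z|\ge2|z-E|$ this is Taylor's theorem, and otherwise the left side is bounded. Sum over the eigenvalues of $X_J$, using $|z-E|=\ell_0/n$ and $|S_J|\le2$. It follows that $X_J$ has $-Y_J/\pi+O(\ell_0)$ eigenvalues in $(-\infty,E]$. By interlacing, this number differs from $N(E)$ by at most $\ell_0$.
\end{proof}

The martingale just obtained has an essentially Gaussian Laplace transform.

\begin{proposition}\label{coupling}
Put $V=(\nu/\beta)\log(n|I|/\ell_0)$. On an enlarged probability space there is a random variable $M$ such that
\begin{gather}
\Prob\big(|\pi\cN(I)-M|>C\ell_0\big)\le Ce^{-c\ell_0^2},\label{close}\\
\log\E e^{tM}=\tfrac12t^2\big(V+O(1)\big),\qquad |t|\le c\ell_0 .\label{laplace}
\end{gather}
\end{proposition}
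\begin{proof}
Label the objects attached to the endpoint $E_a$ by $a$, and put $s_1=-1$, $s_2=1$. By Proposition \ref{decomp}, $\pi\cN(I)=\sum_{j<J}\chi_{j+1}+O(\ell_0)$ outside an event of probability $Ce^{-c\ell_0^2}$, where
\[
\chi_{j+1}=\sum_{a\le\nu}s_a\im(m_a\xi^a_{j+1}).
\]
This is $q_{A_j/n}$ plus a bounded deterministic multiple of the independent entry $X_{j+1,j+1}$, with
\[
A_j=\sum_{a\le\nu}\frac{s_a}{2i}\big(m_aG_j^a-\bar m_a(G_j^{a})^*\big).
\]
On $\cG_j$ we have $\|A_j\|\le Cn/l_j$, $\|A_j\|_\HS^2\le Cn^2/l_j$ and $\|A_j^{\rm d}\|_\HS^2\le C\varepsilon_j^2n^2/l_j$. For $|t|\le c\ell_0$ we also have $(|t|/l_j)^{1/2}\le C\varepsilon_j$, and the diagonal entry contributes $O(t^2/n)$. Proposition \ref{sharp} therefore gives
\begin{equation}\label{step}
\log\E_je^{t\chi_{j+1}}=t^2\Big(\frac{\tr A_j^2}{\beta n^2}+O(\varepsilon_j/l_j)\Big).
\end{equation}

Dropping the index $j$, we have
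\[
\tr A^2=\tfrac12\sum_{a,b}s_as_b\re\big(m_a\bar m_b\tr G^a(G^b)^*-m_am_b\tr G^aG^b\big).
\]
Put $u_{ab}=m_a\bar m_b$. Then $z^a-\overline{z^b}=(m_a-\bar m_b)(u_{ab}^{-1}-\tau)$, and this has modulus at least $cl/n$. By the resolvent identity,
\[
\frac1n\tr G^a(G^b)^*=\frac{S^a-\overline{S^b}}{z^a-\overline{z^b}}=\frac{\tau u_{ab}}{1-\tau u_{ab}}+O(n\delta/l).
\]
We claim that $n^{-1}\tr G^aG^b=O(n\varepsilon/l)$. If $|z^a-z^b|\le\delta^{1/2}\eta^a$, this follows from the bounds on $S'$ and $S''$ in (\ref{derivs}). Otherwise the resolvent identity gives the value $\tau m_am_b/(1-\tau m_am_b)+O(n\delta^{1/2}/l)$. The first term here is bounded, because $\theta_a+\theta_b$ stays away from $0$ and $2\pi$. This proves the claim.

Since $\tau u^2/(1-\tau u)=u/(1-\tau u)-u$, the relation (\ref{step}) becomes
\begin{equation}\label{step2}
\log\E_je^{t\chi_{j+1}}=\tfrac12t^2\big(v_j+O(\varepsilon_j/l_j)\big),\qquad
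v_j=\frac1{\beta n}\sum_{a,b}s_as_b\re\frac{u_{ab}}{1-\tau_ju_{ab}} .
\end{equation}
The numbers $v_j$ are deterministic, and they are non-negative because $u_{aa}=1=|u_{ab}|$. Comparison with an integral gives
\[
\sum_{j<J}v_j=-\frac1\beta\sum_{a,b}s_as_b\log|1-\tau_Ju_{ab}|+O(1)=V+O(1).
\]
In the last step we used $1-\tau_J=\ell_0/n$ and, for $\nu=2$, that $|1-\tau_Ju_{12}|$ is comparable to $\ell_0/n+|I|$, hence to $|I|$.

Whenever $\cG_j$ fails, replace $\chi_{j+1}$ by an independent centred Gaussian variable of variance $v_j$. Let $M$ be the sum of the resulting increments. Then (\ref{close}) follows from Lemma \ref{good}. The estimate (\ref{step2}) now holds almost surely at every step, so successive conditioning and (\ref{sums}) give (\ref{laplace}).
\end{proof}

\section{Tail asymptotics}\label{asymptotics}

Our main result follows by choosing $\ell_0$ small compared with $\kappa$, yet large enough for the exceptional event in (\ref{close}) to be negligible.

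\begin{theorem}
Let $X$ be a Wigner matrix as in Section 2. Let $I$ be a half-line ($\nu=1$, $|I|=1$) or an interval ($\nu=2$) with bulk endpoints. There are $C,c>0$, depending only on $K_0$ and $\sigma$, with the following property. If
\[
0<\kappa\le c\,n|I|,\qquad L=\log(n|I|/\kappa),\qquad \kappa^2\ge L,
\]
then for either sign
\begin{equation}\label{main}
\Big|\log\Prob\big(\pm\cN(I)\ge\kappa\big)+\frac{\beta\pi^2\kappa^2}{2\nu L}\Big|\le C\Big(\frac\kappa{L^{1/2}}+\frac{\kappa^2}{L^{3/2}}\Big).
\end{equation}
In particular (\ref{law}) holds, as does the same formula for the lower tail.
\end{theorem}
\begin{proof}
The two signs are treated identically, and we take the upper one. Put $x=\kappa/\sqrt L\ge1$ and $\ell_0=\lceil Kx\rceil$, where $K$ is a large constant to be fixed below. Once $K$ is fixed, a small value of $c$ in the statement ensures that $L\ge4K^2$ and that $L$ is as large as we need. Then $\ell_0\le\kappa$, Proposition \ref{coupling} applies, and
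\[
V=\frac\nu\beta\big(L+O(\log L)\big),\qquad
\frac{\pi^2\kappa^2}{2V}=\frac{\beta\pi^2x^2}{2\nu}+O\Big(\frac{x^2}{\sqrt L}\Big).
\]
The constants $C$, and those in $O(\cdot)$, are independent of $K$ in this proof. Every Laplace variable used below is $O(x/\sqrt L)$, and so lies in the range of (\ref{laplace}).

The exponential Markov inequality with $t=\pi\kappa/V$ gives
\begin{equation}\label{upper}
\log\Prob(M\ge\pi\kappa-C\ell_0)\le-\frac{\beta\pi^2x^2}{2\nu}+O\Big(\frac{Kx^2}{\sqrt L}\Big).
\end{equation}

For the lower bound let $\Prob_t$, $t>0$, have density proportional to $e^{tM}$. By (\ref{laplace}),
\[
\log\E_te^{s(M-tV)}\le C(1+t)^2\qquad\text{for}\quad s=\pm(1+t)/\sqrt V .
\]
Hence $\Prob_t(|M-tV|\le a)\ge\frac12$ for $a=C_1(1+t)\sqrt V$, with $C_1$ a suitable constant. Choose $t$ so that $tV-a=\pi\kappa+C\ell_0$. This equation is linear in $t$, and its solution satisfies
\[
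t=\frac{\pi\kappa}V\Big(1+O\Big(\frac K{\sqrt L}+\frac1x\Big)\Big).
\]
Undoing the change of measure,
\begin{equation}\label{lower}
\log\Prob(M\ge\pi\kappa+C\ell_0)\ge\log\E e^{tM}-t(tV+a)-\log2
=-\frac{\beta\pi^2x^2}{2\nu}+O\Big(x+\frac{Kx^2}{\sqrt L}\Big).
\end{equation}

The probability in (\ref{lower}) is at least $e^{-Cx^2}$, while the one in (\ref{close}) is at most $Ce^{-cK^2x^2}$. Fix $K$ so that the latter is at most half the former for all $x\ge1$. Then $\Prob(\cN(I)\ge\kappa)$ is at least half the probability in (\ref{lower}), and at most twice the probability in (\ref{upper}). This is (\ref{main}).
\end{proof}

One consequence is a pair of uniform bounds.

\begin{corollary}\label{bounds}
For $0<\kappa\le n$, and for every interval $I$ with bulk endpoints,
\[
\Prob\big(|n_+-\tfrac12n|\ge\kappa\big)\le C\exp\Big(-\frac{c\kappa^2}{\log(2+n/\kappa)}\Big),\qquad
\Prob(\text{no eigenvalue in }I)\le Ce^{-c(n|I|)^2}.
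\]
\end{corollary}
\begin{proof}
After decreasing the constant $c$ of the Theorem, (\ref{main}) gives $\log\Prob(\pm\cN(I)\ge\kappa)\le C-c\kappa^2/L$. This inequality is trivial when $\kappa^2<L$. It gives the first bound for $\kappa\le cn$, and monotonicity in $\kappa$ gives the rest. For the second bound use $\mu_{\rm sc}(I)\ge\sigma|I|/\pi$, and take $\kappa$ to be a small multiple of $n|I|$.
\end{proof}

We can now return to the generating function (\ref{MGF}) and the variance.

\begin{corollary}
If $s$ is real, with $|s|\sqrt{\log n}\to\infty$ and $s/n\to0$, then
\[
\log Z_n(s)+\tfrac12sn=(1+o(1))\frac{s^2}{2\beta\pi^2}\log\frac n{|s|}.
\]
Moreover $\Delta_n\sim\log n/(\beta\pi^2)$.
\end{corollary}
\begin{proof}
Choose the sign of $T=\pm(n_+-\frac12n)$ so that $e^{sn/2}Z_n(s)=\E e^{|s|T}$, and write $s$ for $|s|$. Put $\kappa_*=s\log(n/s)/(\beta\pi^2)$, so that $s\kappa_*\to\infty$ and $\kappa_*=o(n)$. For fixed $A>1$, (\ref{main}) gives
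\[
\log\Prob(T\ge\kappa)=-(1+o(1))\frac{s\kappa^2}{2\kappa_*}
\]
uniformly on $[\kappa_*/A,A\kappa_*]$. The lower bound follows from $\E e^{sT}\ge e^{s\kappa_*}\Prob(T\ge\kappa_*)$. For the upper bound use
\[
\E e^{sT}\le1+\int_0^nse^{s\kappa}\Prob(T\ge\kappa)\,d\kappa .
\]
The range just considered contributes $e^{(1+o(1))s\kappa_*/2}$, and smaller $\kappa$ contribute at most $e^{s\kappa_*/A}$. If $A$ is large then $\Prob(T\ge\kappa)\le Ce^{-2s\kappa}$ for $\kappa\ge A\kappa_*$, by Corollary \ref{bounds}. This proves the first assertion.

For the second, Proposition \ref{coupling} with $\ell_0=\lceil(\log n)^{1/4}\rceil$ recovers the known convergence of $\pi(n_+-\frac12n)\sqrt{\beta/\log n}$ to a standard Gaussian variable. Corollary \ref{bounds} makes its square uniformly integrable.
\end{proof}

\begin{remark}
Universality ends at $\kappa=o(n)$. Fix $\delta\in(0,\frac12]$. By Corollary \ref{bounds}, the Gaussian orthogonal ensemble has $n_+\ge(\frac12+\delta)n$ with probability at most $Ce^{-c_\delta n^2}$. Now let the entries equal $0$ with probability $1-p$, and $\pm p^{-1/2}$ with probability $p/2$ each. Then $X$ is diagonal with positive entries with probability $(1-p)^{n(n-1)/2}(p/2)^n$. For $p<\frac12$ and large $n$ this exceeds $e^{-pn^2}$. Taking $p<c_\delta$ shows that the exponent at $\kappa=\delta n$ depends on the law of the entries.
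\end{remark}

\begin{remark}
The sub-Gaussian hypothesis cannot be replaced by tails $e^{-t^\alpha}$ with $\alpha<2$. For such tails, making every $x_{ii}$ exceed $3\sqrt n$ costs only $\exp(-Cn^{1+\alpha/2})$, and typically produces $n_+=n$. This is the mechanism of \cite{BC}.
\end{remark}

\begin{remark}
At $\kappa=\delta n$, the Theorem shows that the upper and lower limits of $-n^{-2}\log\Prob(n_+\ge(\frac12+\delta)n)$ both have the form
\[
\frac{\beta\pi^2\delta^2}{2\log(1/\delta)}\Big(1+O\big(\log^{-1/2}(1/\delta)\big)\Big),\qquad \delta\to0 .
\]
The logarithmic singularity of the rate function of \cite{MNSV} is therefore common to all these ensembles. We do not prove that the limit exists for fixed $\delta$. Our lower bounds concern tail probabilities, and not the individual probabilities $p(n_+,n)$.
\end{remark}

\end{document}
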